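# Recurrent measure-valued SIR epidemics: free field equilibrium and self-organized criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** The measure-valued SIR epidemic studied by Lalley, Perkins and Zheng is a super-Brownian motion whose growth rate $\theta$ is depleted by its own local time $L$. We let such epidemics recur on a torus of dimension $d\le3$. In each season infection is imported with density $\alpha$, the epidemic runs its course, and $\theta$ is replaced by $\theta-L_\infty+r$. We show that for all $\alpha,r>0$ a Gaussian free field of mass $\sqrt{2\alpha/r}$ is an exact equilibrium of this chain, and that it attracts every absolutely continuous initial law. On a lattice torus it attracts every initial state. As $\alpha/r\to0$ the equilibrium becomes critical without any tuning. In dimension three it lies exactly at the epidemic threshold, and the probability of an outbreak larger than $n$ is of order $n^{-1/5}$, up to a cutoff of order $(r/\alpha)^{5/4}$. In dimension two the power law is replaced by the square root of a logarithm. The proofs rest on a reflection principle that links the epidemic to the free field.

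## 1. Introduction

### 1.1. Spatial epidemics and their recurrence

Near its threshold, the SIR model of Kermack and McKendrick (1927) is governed by a competition between branching and the exhaustion of susceptibles. For a homogeneously mixing population this was made precise by Aldous (1997), Martin-Löf (1998) and Dolgoarshinnykh and Lalley (2006). For large villages at the sites of $\mathbb Z^d$, $d\le3$, Lalley (2009) and Lalley and Zheng (2010) obtained as a scaling limit the measure-valued process defined by

$$
X_t(\phi)=\mu(\phi)+\int_0^tX_s\big(\tfrac12\Delta\phi+\theta\phi-L_s\phi\big)\,ds+M_t(\phi).\tag{1.1}
$$

Here $X_t$ is the distribution of infected mass, $L_t$ is the continuous density of $\int_0^tX_s\,ds$, and $M(\phi)$ is a continuous martingale with $[M(\phi)]_t=\int_0^tX_s(\phi^2)\,ds$. Lalley, Perkins and Zheng (2014), cited below as LPZ, proved that in $d=2,3$ there is a threshold $\theta_c\in(0,\infty)$ for survival. The corresponding bounds for range-$R$ percolation are due to Frei and Perkins (2016) and Hong (2023).

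These results concern one outbreak, in a homogeneous population whose parameter $\theta$ is chosen by the modeller. Diseases such as measles return, however, and births restore the susceptibles in between [Bartlett (1957)]. The field $\theta$ met by an outbreak is then whatever its predecessors left behind. Rhodes and Anderson (1996) found power laws in the sizes of recurrent measles outbreaks on islands, and connected them with self-organized criticality. This raises two questions for the model (1.1). What field of susceptibles do repeated epidemics create? Is it critical, and if so, with what exponent? We answer both.

Let $d\le3$, and let $\mathbb T$ be the *continuous torus* $(\mathbb R/\ell\mathbb Z)^d$. We also allow the *lattice torus* $(a\mathbb Z/\ell\mathbb Z)^d$, where $0<a\le1$ and $\ell/a$ is an integer. There each site has volume $a^d$ and $\Delta f(x)=a^{-2}\sum_{y\sim x}(f(y)-f(x))$.

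In (1.1) we let $\theta$ depend on position, and call it the *landscape*. It is the excess of susceptibles over the level at which each case produces one further case on average. On $\mathbb T$ the epidemic dies out, leaving the landscape $\theta-L_\infty$.

Fix an *importation density* $\alpha>0$ and a *replenishment* $r>0$. The *recurrent epidemic* is the Markov chain

$$
\theta_{j+1}=\theta_j-L^{(j)}_\infty+r,\tag{1.2}
$$

where, given the past, $(X^{(j)},L^{(j)})$ solves (1.1) with $\theta=\theta_j$ and $\mu=\alpha\,dx$. Nothing has been tuned here: in the continuum, arbitrary diffusion, branching and depletion constants reduce to those of (1.1) by a change of units (LPZ, Section 2.5).

### 1.2. Main results: Equilibrium

Set

$$
m^2=\frac{2\alpha}{r},\qquad A=m^2-\Delta,\qquad G=A^{-1}.
$$

Let $\gamma$ be the law of the Gaussian field on $\mathbb T$ with constant mean $r/2-\alpha/r$ and covariance $G$. This is the Gaussian free field of mass $m$, shifted by a constant. On the continuous torus it is only a distribution when $d\ge2$. In Section 2 we show that (1.1) is well posed on a space $\mathcal S$ of landscapes that carries $\gamma$ and contains all continuous functions.

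**Theorem 1.1.** *Let $d\le3$ and $\alpha,r>0$.*

(a) *The law $\gamma$ is stationary for the chain (1.2).*

(b) *The stationary chain is ergodic. If the law of $\theta_0$ is absolutely continuous with respect to $\gamma$, then $P(\theta_j\in B)\to\gamma(B)$ for every Borel set $B\subset\mathcal S$.*

(c) *On a lattice torus this convergence holds for every initial landscape. In particular, $\gamma$ is the only stationary law there.*

In cases (b) and (c), the ergodic theorem shows that long-run frequencies of outbreaks equal their equilibrium probabilities almost surely.

Part (b) covers any smooth landscape perturbed by a free field of arbitrarily large mass, since free fields of different masses are equivalent when $d\le3$. Such a perturbation is arbitrarily small as a distribution. Part (c) shows that the continuum free field arises from any start if we first let $j\to\infty$ and then $a\to0$. We have not proved convergence from a deterministic landscape on the continuous torus.

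### 1.3. Main results: Criticality

The *size* of an outbreak is $|L_\infty|=\int L_\infty(x)\,dx$. Write

$$
\xi=1/m=\sqrt{r/2\alpha},\qquad \varepsilon=\alpha\ell^d
$$

for the correlation length and the mass imported per season.

**Theorem 1.2.** *There are constants $c,C>0$, depending only on $d$, such that the following holds. Let $1\le\xi\le\ell$ and let the landscape have law $\gamma$. Then for $1\le n\le c\,\xi^{1+d/2}$,*

$$
c\min\{1,\varepsilon\,\Phi(n)\}\le P(|L_\infty|\ge n)\le C\min\{1,\varepsilon\,\Phi(n)\},
$$

*where*

$$
\Phi(n)=\begin{cases}n^{-1/5},&d=3,\\ \sqrt{\log(\xi^2/n)},&d=2,\\ \sqrt\xi,&d=1.\end{cases}
$$

*Moreover, $E|L_\infty|=2\varepsilon\xi^2$.*

By Markov's inequality, the last identity shows that in $d=3$ the power law cannot continue beyond sizes of order $\xi^{5/2}$. For comparison, the total mass of a critical branching process has tail exponent $1/2$.

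The next result places the three-dimensional equilibrium exactly at the phase transition. Let $P_\delta$ be the law of an epidemic in the landscape $\theta+\delta$, where $\theta$ has law $\gamma$ and $\delta\in\mathbb R$.

**Theorem 1.3.** *Let $d=3$ and fix $\varepsilon>0$ and $\delta\in\mathbb R$. Along any sequence of parameters with $\xi\to\infty$ and $\ell\ge\xi$,*

$$
\lim_{n\to\infty}\ \limsup_{\xi\to\infty}\ \Big|P_\delta(|L_\infty|>n)-\big(1-e^{-2\varepsilon\max(\delta,0)}\big)\Big|=0 .
$$

Thus major outbreaks are absent in equilibrium, but appear after any uniform increase of the susceptibles.

### 1.4. Proof strategy and heuristics

A formal calculation, not used below, suggests why the free field appears. Let $h$ and $h'$ be two successive landscapes with the mean of $\gamma$ subtracted, and put $L=L_\infty$. At $t=\infty$, equation (1.1) reads

$$
(A+L)h'=(A-L)h-2M_\infty .
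$$

If $L$ were constant and $M_\infty$ an independent white noise of intensity $L$, this recursion would preserve the covariance $A^{-1}$. In reality $L$ is determined by the noise and the landscape, and it is very far from constant.

The proof instead treats the epidemic as a noisy observation of the landscape. If the landscape is Gaussian, Girsanov's formula shows that it stays Gaussian given the epidemic. For the free field, the conditional mean at extinction turns out to be $L_\infty/2$ plus a constant. Subtracting $L_\infty$ reverses the sign of the first term, and stationarity follows from the symmetry of a centered Gaussian law.

Before extinction, the conditional means are martingales whose clocks are capacities of $L_t$. The constant Fourier mode shows that in $d=3$ the capacity exceeds $R$ with probability of order $R^{-1/2}$. The other modes show that capacity $R$ corresponds to size $R^{5/2}$. Together these give the exponent $1/5$.

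### 1.5. Relations with forest fires and free field percolation

The chain (1.2) is a continuum relative of the forest-fire model of Drossel and Schwabl (1992). Self-organized criticality was proved for a mean-field forest fire by Ráth and Tóth (2009). Planar models have been analyzed near the first critical time by van den Berg and Brouwer (2006) and van den Berg and Nolin (2021).

In $d=3$, the simulations of Clar, Drossel and Schwabl (1994) give a tail exponent near $0.23$. Bonachela and Muñoz (2009), using Langevin equations related to (1.1), argued that self-organizing systems without a conservation law generally only hover around a critical point. For the driving (1.2), Theorem 1.2 gives a true power law over a diverging range. We do not claim that the Drossel–Schwabl model has the same exponent.

The exponent $1/5$ is also the volume exponent of free field sign clusters on the metric graph of $\mathbb Z^3$ [Cai and Ding (2024); Drewitz, Prévost and Rodriguez (2024)]. That theory supplied two of our ideas. The reflection is analogous to flipping a cluster [Wolff (1989); Lupu (2016)]. Exploration martingales run by a capacity clock appear in Lupu and Werner (2018) and Ding and Wirth (2020), and the role of capacity in critical exponents is developed in Drewitz, Prévost and Rodriguez (2023). We use no results about metric graphs.

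The Gaussian filtering step is classical in finite dimensions [Liptser and Shiryaev (2001)]. Rough landscapes are handled by a transformation of the kind used by Engländer and Pinsky (1999). For super-Brownian motion in a white noise landscape, see Perkowski and Rosati (2021).

### 1.6. Plan of the paper

Section 2 constructs the epidemic in rough landscapes. Section 3 proves the reflection principle and Theorem 1.1(a), and Section 4 completes the proof of that theorem. Theorems 1.2 and 1.3 are proved in Sections 5 and 6.

*Standing notation.* Brackets $\langle\cdot,\cdot\rangle$ denote the bilinear pairing on $\mathbb T$. The characters are $e_k(x)=e^{ik\cdot x}$ with $k\in(2\pi/\ell)\mathbb Z^d$; on a lattice, $k$ is restricted to $(-\pi/a,\pi/a]^d$. We have $Ae_k=\lambda_ke_k$, where

$$
m^2+c|k|^2\le\lambda_k\le m^2+|k|^2 .
$$

We write $\int_k$ for $\ell^{-d}\sum_k$, so that $\|f\|_2^2=\int_k|\langle f,e_k\rangle|^2$. The space of real trigonometric polynomials is $\mathcal T$, and $\Pi_J$ is the projection onto frequencies $|k|\le J$. For continuous $L\ge0$ put $G_L=(A+L)^{-1}$. This operator preserves positivity, and $0\le G_L\le G$ as quadratic forms.

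## 2. Preliminaries on epidemics in rough landscapes

Throughout this section $\mu$ is a fixed measure with a bounded density. We treat the continuous torus. On a lattice torus $\mathcal S$ consists of all functions, and the same proofs apply with $w=0$, $b=0$ and $q=\theta$.

### 2.1. The martingale problem

Let

$$
\mathcal S=\{\theta=w-\tfrac12\Delta w:\ w\in C^1(\mathbb T)\},\qquad \|\theta\|_{\mathcal S}=\|w\|_\infty+\|\nabla w\|_\infty .
$$

This is a separable Banach space in which smooth functions are dense. It contains $C(\mathbb T)$, because the kernel of $(1-\frac12\Delta)^{-1}$ has an integrable gradient.

If $\theta$ is Gaussian with covariance $G$, then $\nabla w$ has spectral density $O(|k|^{-4})$. Since $d\le3$, the increments of $(1-\Pi_J)\nabla w$ have variance at most $CJ^{-1/2}|x-y|^{1/2}$. Kolmogorov's criterion shows that $\theta\in\mathcal S$ and that $\Pi_J\theta\to\theta$ in $\mathcal S$ in probability, provided the mean of $\theta$ lies in the Sobolev space $H^2$.

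For $\theta\in\mathcal S$ put $b=\nabla w$ and $q=w+\frac12|b|^2$. When $w$ is smooth,

$$
(\tfrac12\Delta+\theta)(e^w\psi)=e^w(\tfrac12\Delta\psi+b\cdot\nabla\psi+q\psi).
$$

Also $\int_0^tX_s(L_s\phi)\,ds=\frac12\langle L_t^2,\phi\rangle$. Write $\tilde X=e^wX$, $\tilde L=e^wL$ and $\tilde\mu=e^w\mu$. For smooth $\theta$, (1.1) is therefore equivalent to

$$
\begin{gathered}
\tilde X_t(\psi)=\tilde\mu(\psi)+\big\langle\tilde L_t,\ \tfrac12\Delta\psi+b\cdot\nabla\psi+(q-\tfrac12L_t)\psi\big\rangle+\tilde M_t(\psi),\\
[\tilde M(\psi)]_t=\langle\tilde L_t,e^w\psi^2\rangle,\qquad\psi\in C^2(\mathbb T).
\end{gathered}\tag{2.1}
$$

This makes sense for every $\theta\in\mathcal S$, and we take it as the definition. A *solution* is a continuous finite measure-valued process $X$ with a jointly continuous local time $L$, such that each $\tilde M(\psi)$ is a local martingale for the filtration $(\mathcal F_t)$ of $X$, with the stated bracket. As usual $\tilde M$ extends to a martingale measure, and we set $M=e^{-w}\tilde M$.

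**Proposition 2.1.** (a) *For each $\theta\in\mathcal S$ a solution exists, and its law $P^\theta$ is unique. It dies out in finite time.*

(b) *The map $\theta\mapsto P^\theta$ is weakly continuous, where paths of $(X,L)$ carry the topology of uniform convergence on $[0,\infty]$.*

(c) *For $f\in\mathcal T$ and $t\le\infty$, the laws $P^{\theta+f}$ and $P^\theta$ are equivalent on $\mathcal F_t$, with density*

$$
\exp\big(M_t(f)-\tfrac12\langle L_t,f^2\rangle\big).\tag{2.2}
$$

### 2.2. Uniform estimates

Let $p_u$ be the heat kernel of $\frac12\Delta$, and let $\tau_i=\inf\{t:\|L_t\|_\infty\ge i\}$.

**Lemma 2.2.** *Let $p\ge2$. Every solution with $\|\theta\|_{\mathcal S}\le\Lambda$ satisfies*

$$
\sup_xE\,L_\infty(x)^p\le C,\qquad P(X_{T+1}\ne0)\le CT^{-1/2},\tag{2.3}
$$

$$
E|\tilde L_t(x)-\tilde L_{t'}(x')|^p\le C_T(|t-t'|+|x-x'|)^{p/8},\qquad t,t'\le T.\tag{2.4}
$$

*The constants depend on $\theta$ only through $\Lambda$. The state $0$ is absorbing.*

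*Proof.* Let $\rho$ be the kernel of $(\beta-\frac12\Delta)^{-1}$. Then $\rho\in L^2$ because $d\le3$, and $\|\nabla\rho\|_1\le C\beta^{-1/2}$. Fix $\beta$ so that $\Lambda\|\nabla\rho\|_1\le1/2$.

Apply (2.1) at time $\tau=T\wedge\tau_i$ with $\psi=(p_u*\rho)(x-\cdot)$, for which $\frac12\Delta\psi=\beta\psi-p_u(x-\cdot)$. Since $\tilde X_\tau(\psi)\ge0$ and $(\beta+q-\frac12L)L$ is bounded above,

$$
(p_u*\tilde L_\tau)(x)\le C+\Lambda\langle\tilde L_\tau,|\nabla\psi|\rangle+\tilde M_\tau(\psi).
$$

Let $y=\sup_x(E\tilde L_\tau(x)^p)^{1/p}$, which is finite. Apply the Minkowski and Burkholder inequalities and let $u\downarrow0$. This gives $y\le C+y/2+C\sqrt y$, so $y\le C$. Letting $i,T\to\infty$ proves the first bound in (2.3).

The total mass $Y_t=\tilde X_t(1)$ has drift at most $C_1Y_t$ and quadratic variation rate at least $c_1Y_t$. Thus $e^{-C_1t}Y_t$ is a nonnegative supermartingale, and $0$ is absorbing.

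Let $z$ solve $z'=\frac12c_1z^2-C_1z$ on $[0,1]$, with $z(1)>0$. For a bounded stopping time $\tau$, Itô's formula shows that $\exp(-z(t)Y_{\tau+t})$ is a submartingale. The value $z(0)$ stays bounded as $z(1)\to\infty$, so

$$
P(Y_{\tau+1}>0\mid\mathcal F_\tau)\le CY_\tau .
$$

Since $E\int_0^\infty Y_t\,dt\le C$, the process $Y$ falls to $T^{-1/2}$ or below by time $T$, except with probability $CT^{-1/2}$. The second bound in (2.3) follows.

For (2.4), put $\Gamma_t=\int_0^{t\vee0}p_s\,ds$. Extend (2.1) to time-dependent test functions [Perkins (2002), Proposition II.5.7], and use $\psi_s=(p_u*\Gamma_{t-s})(x-\cdot)$ on $[0,t]$. As $\psi_s=0$ for $s\ge t$, we get

$$
(p_u*\tilde L_t)(x)=\tilde\mu(\psi_0)+\int_0^T\tilde X_s\big(b\cdot\nabla\psi_s+(q-L_s)\psi_s\big)\,ds+\int_0^T\!\!\int\psi_s\,d\tilde M .
$$

Let $D(y)=\sup_{0\le s\le T}|\Gamma_{t-s}(x-y)-\Gamma_{t'-s}(x'-y)|$, and define $D'$ in the same way from $\nabla\Gamma$. In the Appendix we check that

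$$
\|D\|_2+\|D'\|_1\le C_T(|t-t'|+|x-x'|)^{1/8}.\tag{2.5}
$$

Subtract the identities for $(t,x)$ and $(t',x')$. The first two terms contribute at most

$$
C\langle1+L_T^2,\ p_u*D\rangle+C\langle L_T,\ p_u*D'\rangle .
$$

The stochastic integral has bracket at most $C\langle L_T,(p_u*D)^2\rangle$. Now use the Minkowski and Burkholder inequalities with (2.3) and (2.5), and let $u\downarrow0$. ∎

### 2.3. Existence and uniqueness

*Proof of Proposition 2.1.* We use two standard facts.

First, the martingale problem for a Dawson–Watanabe process with Feller motion and bounded continuous branching rate and drift is well posed, with test functions from a core of the generator [Perkins (2002), Theorem II.5.1]. Without the term $-\frac12L_t$, (2.1) is such a problem for $\tilde X$, with generator $\frac12\Delta+b\cdot\nabla$, branching rate $e^w$ and drift $q$. The space $C^2$ is a core, since $b\cdot\nabla$ is a perturbation of $\Delta$ with relative bound zero.

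Second, let $U$ be predictable with $\int_0^\infty X_s(U_s^2)\,ds$ bounded. By Girsanov's theorem, weighting by $\exp(\iint U\,dM-\frac12\int X_s(U_s^2)\,ds)$ adds $U$ to the growth rate.

Given a solution, take $U_s=L_s1_{s\le\tau_i}$. Under the weighted law, $\tilde X$ is the Dawson–Watanabe process up to time $\tau_i$. Undoing the weighting determines the law of the solution up to $\tau_i$. Since $\tau_i\to\infty$, this proves uniqueness.

For smooth $\theta$, a solution is constructed exactly as in LPZ, Theorem 2.2. One starts from super-Brownian motion, whose local time is jointly continuous [Sugitani (1989)], also after projection to $\mathbb T$. One adds the growth rate $\theta-L$ by Girsanov's theorem up to $\tau_i$. The localization is removed by domination with a super-Brownian motion of growth rate $\max\theta$.

Now let $\theta_J\to\theta$ in $\mathcal S$, and suppose that each $\theta_J$ admits a solution. By (2.4) and Kolmogorov's criterion the local times are tight on bounded time intervals. By (2.1), (2.4) and Burkholder's inequality, so are the processes $\tilde X(\psi)$, and hence so are the processes $X$, as $\mathbb T$ is compact. The extinction bound in (2.3) extends tightness to $[0,\infty]$.

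The expressions $\tilde M_t(\psi)$ and $\tilde M_t(\psi)^2-\langle\tilde L_t,e^w\psi^2\rangle$ are jointly continuous in $w\in C^1$ and the path, and have uniformly bounded moments. Hence every limit point solves (2.1) for $\theta$. Taking $\theta_J$ smooth gives existence, and uniqueness then gives (b). Extinction follows from (2.3).

Finally, replacing $\theta$ by $\theta+f$ is equivalent to replacing $q$ by $q+f$ in (2.1). Taking $U_s=f1_{s\le\tau_i}$ gives (2.2) up to time $\tau_i$. Under both laws $\tau_i=\infty$ for all large $i$, and (c) follows. ∎

## 3. A reflection principle and its consequences

### 3.1. The landscape given the epidemic

In this subsection $m>0$ is arbitrary, and $\mu$ is any measure with a bounded density. Let $\varphi$ be Gaussian with mean $G\mu$ and covariance $G$. Given $\varphi$, run the epidemic from $\mu$ in the landscape $\varphi-m^2/2$. The filtration $(\mathcal F_t)$ is generated by the epidemic alone.

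**Proposition 3.1.** *For each $t\in[0,\infty]$, the conditional law of $\varphi$ given $\mathcal F_t$ is Gaussian, with covariance $G_{L_t}$ and mean*

$$
H_t=\tfrac12L_t+G_{L_t}X_t .\tag{3.1}
$$

*Proof.* First replace $\varphi$ by $\varphi_J=\Pi_J\varphi$, and run the epidemic in $\varphi_J-m^2/2$. On the finite-dimensional space $\Pi_J\mathcal T$, the density of $\varphi_J$ is proportional to

$$
\exp\big(-\tfrac12\langle u,Au\rangle+\mu(u)\big).
$$

Under $P^{-m^2/2}$, equation (1.1) gives

$$
M_t(u)=X_t(u)-\mu(u)+\tfrac12\langle L_t,(A+L_t)u\rangle .
$$

By (2.2) and Bayes' formula, the conditional density of $\varphi_J$ given $\mathcal F_t$ is proportional to

$$
\exp\Big(-\tfrac12\langle u,(A+L_t)u\rangle+X_t(u)+\tfrac12\langle L_t,(A+L_t)u\rangle\Big).
$$

Note that the terms $\mu(u)$ have cancelled.

Fix $f\in\mathcal T$ and take $J$ so large that $\Pi_Jf=f$. Let $u_J\in\Pi_J\mathcal T$ solve $\Pi_J(A+L_t)u_J=f$. Then $\langle\varphi_J,f\rangle$ is conditionally Gaussian, with mean and variance

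$$
X_t(u_J)+\tfrac12\langle L_t,(A+L_t)u_J\rangle\qquad\text{and}\qquad\langle f,u_J\rangle.\tag{3.2}
$$

To pass to the limit, evaluate (3.2) at deterministic states $(X^J,L^J)\to(X,L)$, where $X^J$ converges weakly and $L^J\ge0$ converges uniformly. We have $\|u_J\|_2\le m^{-2}\|f\|_2$ and $Au_J=f-\Pi_J(L^Ju_J)$. So $(u_J)$ is bounded in $H^2$, which embeds compactly in $C(\mathbb T)$ because $d\le3$. Every limit point solves $(A+L)u=f$, so $u_J\to G_Lf$ uniformly. Consequently

$$
(A+L^J)u_J=f+(1-\Pi_J)(L^Ju_J)\to f\quad\text{in }L^2 .
$$

The quantities (3.2) therefore converge to $X(G_Lf)+\frac12\langle L,f\rangle$ and $\langle f,G_Lf\rangle$.

By Proposition 2.1(b), $\varphi_J$ and its epidemic converge jointly in law to $\varphi$ and its epidemic. By the extended continuous mapping theorem, for every bounded continuous functional $\Psi$ of the path up to time $t$,

$$
E\big[\Psi\,e^{i\langle\varphi,f\rangle}\big]=E\Big[\Psi\exp\big(i\langle H_t,f\rangle-\tfrac12\langle f,G_{L_t}f\rangle\big)\Big].
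$$

This identifies the conditional law. ∎

**Corollary 3.2 (Reflection principle).** *The pairs $(X,\varphi)$ and $(X,L_\infty-\varphi)$ have the same law. In particular, $\varphi-L_\infty$ is Gaussian with mean $-G\mu$ and covariance $G$.*

*Proof.* Since $X_\infty=0$, the field $\zeta=\varphi-\frac12L_\infty$ is a centered Gaussian given $\mathcal F_\infty$. Replacing $\zeta$ by $-\zeta$ turns $\varphi$ into $L_\infty-\varphi$. ∎

*Proof of Theorem 1.1(a).* Take $\mu=\alpha\,dx$ and $m^2=2\alpha/r$. Then $G\mu=r/2$, so $\theta_0=\varphi-m^2/2$ has law $\gamma$. By Corollary 3.2, $\varphi-L_\infty+r$ has the law of $\varphi$. Hence $\theta_1$ has law $\gamma$. ∎

### 3.2. Martingales and capacities

From now on $\mu=\alpha\,dx$ and $m^2=2\alpha/r$, and $P$ and $E$ refer to the equilibrium.

Let $f\in\mathcal T$. By Proposition 3.1, the processes $\langle H_t,f\rangle$ and $\langle H_t,f\rangle^2+\langle f,G_{L_t}f\rangle$ are the first two conditional moments of $\langle\varphi,f\rangle$. Thus $\langle H_t,f\rangle$ is a continuous $L^2$-bounded martingale, with

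$$
[\langle H,f\rangle]_t=\langle f,(G-G_{L_t})f\rangle.\tag{3.3}
$$

Put $\mathcal E(z)=m^2\|z\|_2^2+\|\nabla z\|_2^2$. For continuous $L\ge0$ define

$$
c_k(L)=\min_z\big\{\mathcal E(z)+\langle L,|e_k-z|^2\rangle\big\},\qquad\operatorname{cap}(L)=c_0(L).\tag{3.4}
$$

Choosing $z=0$ shows that $c_k(L)\le|L|$. The minimum is attained at $z=G_L(Le_k)$. Since $L-LG_LL=A(G-G_L)A$, its value is

$$
c_k(L)=\lambda_k^2\langle\bar e_k,(G-G_L)e_k\rangle .
$$

In particular, $c_k(L_t)$ is continuous and nondecreasing in $t$.

Define $N^k_t=\lambda_k\langle H_t,e_k\rangle$. Applying (3.3) to the real and imaginary parts of $e_k$, we find that

$$
N^k_t\quad\text{and}\quad|N^k_t|^2-c_k(L_t)\quad\text{are uniformly integrable martingales.}\tag{3.5}
$$

By (3.1),

$$
N^k_0=\varepsilon1_{k=0},\qquad N^k_\infty=\tfrac12\lambda_k\langle L_\infty,e_k\rangle,\qquad N^0_t\ge0.\tag{3.6}
$$

The case $k=0$ gives the first assertion below. The second follows from $c_k(L)\le|L|$ and $\sum_k\lambda_k^{-2}<\infty$:

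$$
E|L_\infty|=2\varepsilon\xi^2,\qquad E\|L_\infty\|_2^2<\infty.\tag{3.7}
$$

## 4. Proof of convergence to equilibrium

Write $L=L_\infty$. Let $h=\varphi-r/2$ and $h'=h+r-L$ be two successive centered landscapes. They have the same law, and

$$
\zeta=\varphi-\tfrac12L=\tfrac12(h+h').
$$

Given $\mathcal F_\infty$, the field $\zeta$ is a centered Gaussian with covariance $G_L\le m^{-2}$. Hence $\langle\zeta,u\rangle$ is defined for every $\mathcal F_\infty$-measurable $u\in L^2(\mathbb T)$, and

$$
E|\langle\zeta,u\rangle|\le m^{-1}E\|u\|_2.\tag{4.1}
$$

### 4.1. A conservation law

**Lemma 4.1.** *If $F$ is bounded and measurable and $F(h')=F(h)$ almost surely, then $E[F(h)\langle h,f\rangle]=0$ for all $f\in\mathcal T$.*

*Proof.* The variable

$$
Y=\langle\zeta,(A+L)f\rangle-\langle h,Af\rangle
$$

is integrable by (3.7) and (4.1). Let $u\in\mathcal T$. Gaussian integration by parts, first given $\mathcal F_\infty$ and then unconditionally, yields

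$$
E\big[e^{i\langle h,u\rangle}\langle\zeta,(A+L)f\rangle\big]=i\langle u,f\rangle\,Ee^{i\langle h,u\rangle}=E\big[e^{i\langle h,u\rangle}\langle h,Af\rangle\big].
$$

Therefore $E[Y\mid h]=0$, and in particular $E[F(h)Y]=0$. Now decompose

$$
Y=\tfrac12\langle h'-h,Af\rangle+r\langle\zeta,f\rangle+\langle\zeta,(L-r)f\rangle.\tag{4.2}
$$

By the hypothesis and stationarity, $E[F(h)\Psi(h')]=E[F(h)\Psi(h)]$ whenever $\Psi(h)$ is integrable. So the first term of (4.2) contributes $0$ to $E[F(h)Y]$, and the second contributes $rE[F(h)\langle h,f\rangle]$.

For the third term, $h-h'=L-r$ gives

$$
\tfrac12\big\langle(\Pi_Jh)^2-(\Pi_Jh')^2,\ f\big\rangle=\big\langle\zeta,\ \Pi_J\big(f\,\Pi_J(L-r)\big)\big\rangle .
$$

The left side is orthogonal to $F(h)$. By (3.7) and (4.1), the right side converges in $L^1$ to $\langle\zeta,(L-r)f\rangle$. Thus the third term contributes $0$, and the lemma follows because $r>0$. ∎

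**Lemma 4.2.** *If $F_0,F_1$ are measurable and $F_1(h')=F_0(h)$ almost surely, then both are almost surely constant.*

*Proof.* After composing with $\arctan$ we may assume that both are bounded. For bounded $F$ and $f\in\mathcal T$, the Cameron–Martin formula gives

$$
EF(h+f)=E\Big[F(h)\exp\big(\langle h,Af\rangle-\tfrac12\langle f,Af\rangle\big)\Big].\tag{4.3}
$$

These exponentials span a dense subspace of $L^2$. So the function $f\mapsto EF(h+f)$ determines $F$ almost everywhere.

By (4.3) and Proposition 2.1(c), the pairs $(h+f,L)$ and $(h,L)$ have equivalent laws. Hence $F_1(h'+f)=F_0(h+f)$ almost surely, for each $f\in\mathcal T$. Taking expectations gives $EF_1(h+f)=EF_0(h+f)$. Thus $F_0$ and $F_1$ agree almost everywhere with a single function $F$.

Each translate $F(\cdot+tf)$ now satisfies the hypothesis of Lemma 4.1. By (4.3),

$$
\frac d{dt}EF(h+tf)=E\big[F(h+tf)\langle h,Af\rangle\big]=0 .
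$$

So $EF(h+f)$ does not depend on $f$, and $F$ is constant. ∎

### 4.2. Proof of Theorem 1.1(b) and (c)

*Proof of* (b). Lemma 4.2 with $F_0=F_1$ gives ergodicity. Let $Q$ be the transition operator of the chain, which is a contraction of $L^2(\gamma)$. We have

$$
\|F\|^2-\|QF\|^2=E\big(F(\theta_1)-QF(\theta_0)\big)^2 .
$$

By Lemma 4.2, the kernel of $V=(I-Q^*Q)^{1/2}$ consists of the constants.

For $F\in L^2(\gamma)$, a telescoping sum gives $\sum_j\|VQ^jF\|^2\le\|F\|^2$. Every weak limit point of $Q^jF$ therefore lies in the kernel of $V$, and so equals $\int F\,d\gamma$. Taking $F=1_B$ proves the convergence for initial densities in $L^2(\gamma)$. General densities follow by approximation in $L^1(\gamma)$. ∎

*Proof of* (c). On a lattice torus $\gamma$ is equivalent to Lebesgue measure. By (b), it suffices to show that $L_\infty$ has a Lebesgue density under each $P^\theta$.

Let $P^*$ be the law of the critical branching system obtained by deleting $\theta\phi-L_s\phi$ from (1.1). It dies out, and Girsanov's theorem, localized at the times $\tau_i$, gives $P^\theta\ll P^*$. So we may work under $P^*$.

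Let $\Omega_t$ be the event that all site masses stay within a factor $2$ of their initial value up to time $t$. In this region $(X,L)$ is a diffusion with smooth coefficients. It satisfies Hörmander's condition: the noise acts on every coordinate of $X$, and brackets with the drift supply the coordinates of $L$. Hence $(X_t,L_t)$ has a density on $\Omega_t$.

Under $P^*$, the conditional law of $L_\infty-L_t$ given $\mathcal F_t$ depends only on $X_t$. By Fubini's theorem, $P^*(L_\infty\in B,\ \Omega_t)=0$ for every Lebesgue null set $B$. Finally, $P^*(\Omega_t)\to1$ as $t\downarrow0$. ∎

## 5. Proof of the outbreak size estimates

In this section $1\le R\le\xi\le\ell$, and constants depend only on $d$. Counting frequencies, dyadically for the second bound, gives

$$
\int_k1_{|k|\le1/R}\asymp R^{-d},\qquad\int_k|k|^{-4}1_{|k|>1/R}\le CR^{4-d}.\tag{5.1}
$$

The variance of the landscape smoothed at scale $R$ is

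$$
v=\int_k\frac{1_{|k|\le1/R}}{\lambda_k}\asymp\begin{cases}1/R,&d=3,\\ \log(2\xi/R),&d=2,\\ \xi,&d=1.\end{cases}\tag{5.2}
$$

In all three cases $v\ge cR^{2-d}$. By (5.1),

$$
g:=\int_k\Big(\frac1{\lambda_k}-\frac1{\lambda_k+R^{-2}}\Big)\le v+CR^{2-d}\le Cv .
$$

Fix a constant $C_0$ such that $\kappa=1/(C_0v)$ satisfies

$$
v\kappa\le\tfrac12,\qquad g\kappa\le\tfrac12 .
$$

Note that $\kappa\le CR^{d-2}$.

### 5.1. Capacity inequalities

Put $W(L)=\int_k\lambda_k^{-1}|\langle L,e_k\rangle|^21_{|k|>1/R}$.

**Lemma 5.1.** *For every continuous $L\ge0$ we have $c_k(L)\ge\operatorname{cap}(L)$. If $\operatorname{cap}(L)\le\kappa$, then also*

$$
c_k(L)\le4(1+R^2|k|^2)\operatorname{cap}(L),\tag{5.3}
$$

$$
|L|\le2\operatorname{cap}(L)+\sqrt{2\operatorname{cap}(L)\,W(L)}.\tag{5.4}
$$

*Proof.* The first claim follows from (3.4), because $\mathcal E(|z|)\le\mathcal E(z)$ and $\big|1-|z|\big|\le|e_k-z|$.

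The function $u=1-G_LL=m^2G_L1$ is nonnegative. It satisfies $u+G(Lu)=1$ and

$$
\operatorname{cap}(L)=\langle L,u\rangle=\langle L,u^2\rangle+\langle Lu,G(Lu)\rangle.\tag{5.5}
$$

For real $y$ we have $\langle L,y\rangle=\langle Ly,u\rangle+\langle Ly,G(Lu)\rangle$. By Cauchy–Schwarz,

$$
\langle L,y\rangle^2\le\operatorname{cap}(L)\big(\langle L,y^2\rangle+\langle Ly,G(Ly)\rangle\big).\tag{5.6}
$$

Take $y=1$ and use $\langle L,GL\rangle\le v|L|^2+W(L)$. Since $v\operatorname{cap}(L)\le1/2$, we get $|L|^2\le2\operatorname{cap}(L)(|L|+W(L))$. This implies (5.4).

Next let $G'$, $u'$ and $\operatorname{cap}'$ be the objects obtained by replacing $A$ with $A+R^{-2}$. The kernel of $G-G'$ is bounded by $g$, and $Lu'\ge0$. So (5.6) with $y=u'$, together with the primed version of (5.5), gives

$$
\operatorname{cap}'(L)^2\le\operatorname{cap}(L)\big(\operatorname{cap}'(L)+g\operatorname{cap}'(L)^2\big).
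$$

Hence $\operatorname{cap}'(L)\le2\operatorname{cap}(L)$.

Let $z$ be the minimizer for $\operatorname{cap}'(L)$, and use $e_kz$ as a trial function in (3.4). Since $\mathcal E(e_kz)\le2\mathcal E(z)+2|k|^2\|z\|_2^2$, we obtain $c_k(L)\le2(1+R^2|k|^2)\operatorname{cap}'(L)$. This proves (5.3). ∎

### 5.2. The upper bound

Let $K=\operatorname{cap}(L_\infty)$. By (3.5), (3.6) and the Dubins–Schwarz theorem, $N^0_t=B_{\operatorname{cap}(L_t)}$ for a Brownian motion $B$ started at $\varepsilon$. Let $T_0$ be the first time that $B$ hits $0$. As $N^0\ge0$, we have $K\le T_0$. Therefore

$$
P(K\ge t)\le\varepsilon t^{-1/2},\qquad E[K\wedge\kappa]\le2\varepsilon\sqrt\kappa.\tag{5.7}
$$

Let $\sigma=\inf\{t:\operatorname{cap}(L_t)\ge\kappa\}$, so that $\{\sigma=\infty\}=\{K<\kappa\}$.

**Lemma 5.2.** $E\big[|L_\infty|;\ K<\kappa\big]\le C\varepsilon R^2$.

*Proof.* For $|k|>1/R$, optional stopping and (5.3) give

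$$
E|N^k_\sigma|^2=E\,c_k(L_\sigma)\le8R^2|k|^2E[K\wedge\kappa].
$$

On $\{K<\kappa\}$ we have $\langle L_\infty,e_k\rangle=2N^k_\sigma/\lambda_k$. Hence, by (5.1),

$$
E[W(L_\infty);K<\kappa]\le4\int_k\frac{E|N^k_\sigma|^2}{\lambda_k^3}1_{|k|>1/R}\le CR^{6-d}E[K\wedge\kappa].
$$

Now (5.4), Cauchy–Schwarz and (5.7) give

$$
E\big[|L_\infty|;K<\kappa\big]\le CR^{3-d/2}E[K\wedge\kappa]\le C\varepsilon R^{3-d/2}\sqrt\kappa\le C\varepsilon R^2.\qquad∎
$$

Combining the lemma with (5.7) and Markov's inequality, we obtain

$$
P\big(|L_\infty|\ge R^{1+d/2}\big)\le\varepsilon\kappa^{-1/2}+C\varepsilon R^{1-d/2}\le C\varepsilon\sqrt v.\tag{5.8}
$$

### 5.3. The lower bound

**Lemma 5.3.** *There are $c_0,c_1\in(0,1)$ such that, for $R\le c_0\xi$,*

$$
P\big(|L_\infty|\ge c_1R^{1+d/2}\big)\ge c\min\{1,\varepsilon\sqrt v\}.
$$

*Proof.* Put $p=\min\{1,\varepsilon/\sqrt\kappa\}$.

*Step 1: the capacity reaches $\kappa$.* By optional stopping,

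$$
\varepsilon=\tfrac12m^2E\big[|L_\infty|;K<\kappa\big]+E[N^0_\sigma;K\ge\kappa].
$$

By Lemma 5.2 the first term is at most $\varepsilon/2$ if $c_0$ is small. Also $E(N^0_\sigma)^2=\varepsilon^2+E[K\wedge\kappa]$. Cauchy–Schwarz and (5.7) now give

$$
P(K\ge\kappa)\ge\frac{\varepsilon^2/4}{\varepsilon^2+2\varepsilon\sqrt\kappa}\ge\frac p{12}.\tag{5.9}
$$

*Step 2: the low frequencies become large.* Consider the finite-dimensional martingale $Z_t=A^{1/2}\Pi_{1/R}H_t$. By (3.5), $\|Z_t\|_2^2-S_t$ is a uniformly integrable martingale, where

$$
S_t=\int_k\frac{c_k(L_t)}{\lambda_k}1_{|k|\le1/R}.
$$

By Lemma 5.1, $S_t\ge v\operatorname{cap}(L_t)$ for all $t$, and $S_t\le8v\operatorname{cap}(L_t)$ for $t\le\sigma$.

Let $\sigma'$ be the first time that $\operatorname{cap}(L_t)$ reaches $\kappa/16$. Then $P(\sigma'<\infty)\le4p$ by (5.7). On $\{K\ge\kappa\}$,

$$
S_\infty-S_{\sigma'}\ge v\kappa/2=1/(2C_0).
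$$

Put $\eta^2=1/(192C_0)$ and $\tau=\inf\{t\ge\sigma':\|Z_t\|_2\ge\eta\}$. On $\{\sigma'<\infty\}$, either $\tau=\sigma'$ or $\|Z_\tau\|_2\le\eta$. Hence

$$
E[S_\tau-S_{\sigma'};\sigma'<\infty]=E\big[\|Z_\tau\|_2^2-\|Z_{\sigma'}\|_2^2;\sigma'<\infty\big]\le4\eta^2p .
$$

It follows that $P(K\ge\kappa,\ \tau=\infty)\le8C_0\eta^2p=p/24$. With (5.9), this gives $P(\tau<\infty)\ge p/24$.

*Step 3: they remain large with positive probability.* On $\{\tau<\infty\}$ put $y=Z_\tau/\|Z_\tau\|_2$. Given $\mathcal F_\tau$, the variable $\langle y,Z_\infty-Z_\tau\rangle$ has mean zero. By (3.3), its conditional variance is at most $\langle A^{1/2}y,GA^{1/2}y\rangle=1$. By the one-sided Chebyshev inequality, it exceeds $-\eta/2$ with conditional probability at least $\eta^2/(4+\eta^2)$. Thus

$$
P(\|Z_\infty\|_2\ge\eta/2)\ge cp .
$$

Finally, $Z_\infty=\frac12A^{1/2}\Pi_{1/R}L_\infty$, so (5.1) gives

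$$
\|Z_\infty\|_2^2\le\tfrac14|L_\infty|^2\int_k\lambda_k1_{|k|\le1/R}\le CR^{-2-d}|L_\infty|^2 .
$$

The lemma follows. ∎

*Proof of Theorem 1.2.* Apply (5.8) with $R^{1+d/2}=n$, and Lemma 5.3 with $c_1R^{1+d/2}=n$. If $1\le n\le c\,\xi^{1+d/2}$ and $c$ is small enough, both values of $R$ are admissible. For both, $\sqrt v\asymp\Phi(n)$ by (5.2). The mean was computed in (3.7). ∎

## 6. Proof of criticality when $d=3$

*Proof of Theorem 1.3.* We first find the limit law of the capacity $K$. By the Cameron–Martin formula, shifting the landscape by $\delta$ weights the joint law of landscape and epidemic by

$$
\exp\Big(\delta\big(m^2\langle\varphi,1\rangle-\varepsilon\big)-\tfrac12\delta^2m^2\ell^3\Big).
$$

By Proposition 3.1, given $\mathcal F_\infty$ the variable $m^2\langle\varphi,1\rangle$ is Gaussian. Its mean is $N^0_\infty=B_K$, and its variance is $m^4\langle1,G_{L_\infty}1\rangle=m^2\ell^3-K$. Hence

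$$
\frac{dP_\delta}{dP}\Big|_{\mathcal F_\infty}=\exp\big(\delta(B_K-\varepsilon)-\tfrac12\delta^2K\big).\tag{6.1}
$$

On $\{K\le t\}$ this density is at most $\exp(|\delta|\sup_{s\le t}|B_s-\varepsilon|)$. Its second moment on that event is therefore bounded uniformly in $\xi$ and $\ell$.

By Theorem 1.2, $|L_\infty|$ is tight under $P$ as $\xi\to\infty$. So $B_K=\frac12m^2|L_\infty|\to0$ in probability. Now $K\le T_0$, the law of $B$ does not depend on $\xi$, and $B$ is bounded away from zero on compact subsets of $[0,T_0)$. It follows that $T_0-K\to0$ in probability. By (6.1),

$$
P_\delta(K\le t)\longrightarrow U(t):=E\big[e^{-\delta\varepsilon-\delta^2T_0/2};\ T_0\le t\big].
$$

As $t\to\infty$,

$$
U(t)\uparrow e^{-\delta\varepsilon-|\delta|\varepsilon}=e^{-2\varepsilon\max(\delta,0)}.
$$

It remains to pass from capacity to size. We have $K\le|L_\infty|$. Cauchy–Schwarz applied to (6.1) gives the other direction, so

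$$
P_\delta(K\le t)-C_t\,P(|L_\infty|>n)^{1/2}\ \le\ P_\delta(|L_\infty|\le n)\ \le\ P_\delta(K\le n).
$$

Let $\xi\to\infty$, then $n\to\infty$, and then $t\to\infty$. ∎

## Appendix: Proof of (2.5)

We have $p_s\le Cp_{s'}$ for $s\le s'\le3s$. Hence, for $0\le u\le u+\eta\le T$,

$$
\int_u^{u+\eta}p_s(y)\,ds\le C\int_0^{3T}\min\{1,\eta/s\}\,p_s(y)\,ds .
$$

This is immediate if $u\le\eta$. If $u>\eta$, compare $p_s$ with its average over $[2u,3u]$. The right side does not depend on $u$. The same argument applies to $s^{-1/2}p_{2s}$, which dominates $|\nabla p_s|$ up to a constant.

For spatial increments, bound the supremum in the definition of $D$ by $\int_0^T|p_s(x-y)-p_s(x'-y)|\,ds$, and do likewise for $D'$.

For $s\le6T$ and $d\le3$ we have $\|p_s\|_2\le Cs^{-3/4}$ and $\|\nabla p_s\|_1\le Cs^{-1/2}$. One further spatial derivative costs a factor $s^{-1/2}$. Minkowski's inequality therefore gives

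$$
\|D\|_2+\|D'\|_1\le C_T\int_0^{3T}s^{-3/4}\min\Big\{1,\ \frac{|t-t'|}s+\frac{|x-x'|}{\sqrt s}\Big\}\,ds .
$$

The bound $\min\{1,y\}\le y^{1/8}$ now yields (2.5). ∎

## References

Aldous, D. (1997). Brownian excursions, critical random graphs and the multiplicative coalescent. *Ann. Probab.* **25** 812–854.

Bartlett, M. S. (1957). Measles periodicity and community size. *J. Roy. Statist. Soc. Ser. A* **120** 48–70.

Bonachela, J. A. and Muñoz, M. A. (2009). Self-organization without conservation: true or just apparent scale-invariance? *J. Stat. Mech.* P09009.

Cai, Z. and Ding, J. (2024). Incipient infinite clusters and volume growth for Gaussian free fields and loop soups on metric graphs. arXiv:2412.05709.

Clar, S., Drossel, B. and Schwabl, F. (1994). Scaling laws and simulation results for the self-organized critical forest-fire model. *Phys. Rev. E* **50** 1009–1018.

Ding, J. and Wirth, M. (2020). Percolation for level-sets of Gaussian free fields on metric graphs. *Ann. Probab.* **48** 1411–1435.

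Dolgoarshinnykh, R. G. and Lalley, S. P. (2006). Critical scaling for the SIS stochastic epidemic. *J. Appl. Probab.* **43** 892–898.

Drewitz, A., Prévost, A. and Rodriguez, P.-F. (2023). Critical exponents for a percolation model on transient graphs. *Invent. Math.* **232** 229–299.

Drewitz, A., Prévost, A. and Rodriguez, P.-F. (2024). Cluster volumes for the Gaussian free field on metric graphs. arXiv:2412.06772.

Drossel, B. and Schwabl, F. (1992). Self-organized critical forest-fire model. *Phys. Rev. Lett.* **69** 1629–1632.

Engländer, J. and Pinsky, R. G. (1999). On the construction and support properties of measure-valued diffusions on $D\subseteq\mathbb R^d$ with spatially dependent branching. *Ann. Probab.* **27** 684–730.

Frei, S. and Perkins, E. (2016). A lower bound for $p_c$ in range-$R$ bond percolation in two and three dimensions. *Electron. J. Probab.* **21**.

Hong, J. (2023). An upper bound for $p_c$ in range-$R$ bond percolation in two and three dimensions. *Ann. Inst. Henri Poincaré Probab. Stat.* **59**.

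Kermack, W. and McKendrick, A. (1927). A contribution to the mathematical theory of epidemics. *Proc. Roy. Soc. London A* **115** 700–721.

Lalley, S. P. (2009). Spatial epidemics: Critical behavior in one dimension. *Probab. Theory Related Fields* **144** 429–469.

Lalley, S. P., Perkins, E. A. and Zheng, X. (2014). A phase transition for measure-valued SIR epidemic processes. *Ann. Probab.* **42** 237–310.

Lalley, S. P. and Zheng, X. (2010). Spatial epidemics and local times for critical branching random walks in dimensions 2 and 3. *Probab. Theory Related Fields* **148** 527–566.

Liptser, R. S. and Shiryaev, A. N. (2001). *Statistics of Random Processes II*, 2nd ed. Springer, Berlin.

Lupu, T. (2016). From loop clusters and random interlacements to the free field. *Ann. Probab.* **44** 2117–2146.

Lupu, T. and Werner, W. (2018). The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph. *Probab. Theory Related Fields* **171** 775–818.

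Martin-Löf, A. (1998). The final size of a nearly critical epidemic, and the first passage time of a Wiener process to a parabolic barrier. *J. Appl. Probab.* **35** 671–682.

Perkins, E. (2002). Dawson–Watanabe superprocesses and measure-valued diffusions. *Lecture Notes in Math.* **1781** 125–324. Springer, Berlin.

Perkowski, N. and Rosati, T. (2021). A rough super-Brownian motion. *Ann. Probab.* **49** 908–943.

Ráth, B. and Tóth, B. (2009). Erdős–Rényi random graphs + forest fires = self-organized criticality. *Electron. J. Probab.* **14** 1290–1327.

Rhodes, C. J. and Anderson, R. M. (1996). Power laws governing epidemics in isolated populations. *Nature* **381** 600–602.

Sugitani, S. (1989). Some properties for the measure-valued branching diffusion processes. *J. Math. Soc. Japan* **41** 437–462.

van den Berg, J. and Brouwer, R. (2006). Self-organized forest-fires near the critical time. *Comm. Math. Phys.* **267** 265–277.

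van den Berg, J. and Nolin, P. (2021). Near-critical 2D percolation with heavy-tailed impurities, forest fires and frozen percolation. *Probab. Theory Related Fields* **181** 211–290.

Wolff, U. (1989). Collective Monte Carlo updating for spin systems. *Phys. Rev. Lett.* **62** 361–364.
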